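\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\El}{El}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Entrywise $\ell_p$ Low-Rank Approximation:\\ Every Finite $p$, No Extra Rank, and Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the \emph{entrywise $\ell_p$ low-rank approximation} problem, the input is an $n\times d$ matrix $A$, where $n\ge d$, and an integer $k$. One seeks a matrix $B$ of rank at most $k$ that minimizes $(\sum_{i,j}|A_{ij}-B_{ij}|^p)^{1/p}$. For fixed $k$, polynomial-time approximation schemes are known when $p\le 2$ and when $p$ is an even integer.

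We give an approximation scheme for every real $p>0$. For fixed $p$, it finds a $(1+\eps)$-approximate solution of rank at most $k$ in $2^{\poly(k/\eps)}\cdot nd\log^2 n$ time. This settles the remaining exponents $p>2$. It also improves the known schemes for $p<2$, which either take $n^{\poly(k/\eps)}$ time or return a matrix of rank $3k$. The algorithm enumerates grid points around a crude solution, following an idea from near-neighbor search for curves, and it has a deterministic version.

The method extends to tensors of any fixed order. Finally, we show that for $p=\infty$ and $k=2$ there is no polynomial-time approximation scheme unless $\mathrm{P}=\mathrm{NP}$, and that the doubly exponential dependence of our running time on $p$ is necessary under the Exponential Time Hypothesis.
\end{abstract}

{\small\setcounter{tocdepth}{1}\tableofcontents}
\newpage

\section{Introduction}

Replacing a data matrix by a matrix of small rank is a basic step in compression, denoising and factor analysis. When the error is the sum of the squared entries of the difference, the singular value decomposition gives the best replacement. Other exponents are often more suitable. An exponent below $2$ limits the influence of corrupted entries, and an exponent above $2$ forces the error to be spread more evenly.

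Let $A$ be a real $n\times d$ matrix with $n\ge d$, and write $\|A\|_p=(\sum_{i,j}|A_{ij}|^p)^{1/p}$. In \emph{entrywise $\ell_p$ low-rank approximation} ($\ell_p$-LRA), the task is to minimize $\|A-B\|_p$ over matrices $B$ of rank at most $k$. We denote the minimum by $\OPT$. The problem is NP-hard already for $p=1$ and $k=1$~\cite{GV18}. One therefore asks for a \emph{polynomial-time approximation scheme} (PTAS): an algorithm that achieves error $(1+\eps)\OPT$ in polynomial time whenever $p$, $k$ and $\eps$ are fixed. Table~\ref{tbl:results} lists the closest earlier results.

Song, Woodruff and Zhong~\cite{SWZ17} obtained a $\poly(k,\log n)$-approximation for $1\le p<2$. Chierichetti et al.~\cite{CGK17} showed that, for every $p\ge1$, some $k$ columns of $A$ span a $(k+1)$-approximation. Column selection was analyzed further in~\cite{DWZ19,MW21,WY23}.

Ban et al.~\cite{BBB19} gave a PTAS for $0<p<2$. It runs in $n^{\poly(k/\eps)}$ time on matrices with polynomially bounded integer entries. Their algorithm guesses a small $p$-stable sketch of a factor of the optimal matrix. Such sketches do not exist for $p>2$. In that range they obtained a $(3+\eps)$-approximation, and the existence of a PTAS was left open.

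Mahankali and Woodruff~\cite{MW21} reduced the time for $1\le p<2$ to $2^{\poly(k/\eps)}+\poly(n)$, at a cost in rank. They first compute a crude solution of rank $k$, and then approximate its residual, with additive error, by a matrix of rank $2k$. The sum has error $(1+\eps)\OPT$ and rank up to $3k$.

Most recently, Anderson, Bakshi and Hopkins used the Sherali--Adams hierarchy to obtain an additive approximation scheme~\cite{ABH26a}, and then a PTAS for even integers $p$~\cite{ABH26b}. To our knowledge, two questions have remained open. Is there a PTAS for the other exponents $p>2$, for example for $p=3$? And can a $(1+\eps)$-approximation of rank $k$ be found in $f(k,\eps)\cdot\poly(n)$ time when $p\neq2$, for example for $p=1$?

\paragraph{Our results.}
The answer to both questions is yes. For every real $p\ge1$ we find a matrix of rank at most $k$ and error at most $(1+\eps)\OPT$ in
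\[
2^{(k/\eps)^{O(p)}}\cdot nd\log^2 n
\]
time (Theorem~\ref{thm:main}). For $0<p<1$ the first factor becomes $2^{\poly(k/(p\eps))}$ (Theorem~\ref{thm:small}). Thus, for fixed parameters, the time is nearly linear in the size of $A$. We count arithmetic operations, and the count does not depend on the magnitudes of the entries. The algorithm is randomized, and a deterministic version takes nearly quadratic time (Theorem~\ref{thm:det}).

The same method applies to tensors of any fixed order (Theorem~\ref{thm:tensor}). For multilinear rank the guarantee is again $(1+\eps)\OPT$. For CP rank there is also an arbitrarily small additive term, which cannot be avoided.

The restriction to finite $p$ is necessary. For $p=\infty$ and $k=2$, approximation within some constant factor greater than $1$ is NP-hard (Theorem~\ref{thm:hard}). The same reduction shows that, under the Exponential Time Hypothesis (ETH), the factor $2^{2^{O(p)}}$ that we pay for fixed $k$ and $\eps$ cannot be lowered to $2^{2^{o(p)}}$.

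\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|l|l|}
\hline
Exponent & Approx. & Rank & Time & Comments\\ \hline\hline
$0<p<2$ & $1+\eps$ & $k$ & $n^{\poly(k/\eps)}$ & bounded entries, \cite{BBB19}\\ \hline
$1\le p<2$ & $1+\eps$ & $3k$ & $2^{\poly(k/\eps)}+\poly(n)$ & \cite{MW21}\\ \hline
$2<p<\infty$ & $3+\eps$ & $k$ & polynomial for fixed $k,\eps$ & \cite{BBB19}\\ \hline
$p=4,6,8,\dots$ & $1+\eps$ & $k$ & polynomial for fixed $k,\eps$ & \cite{ABH26b}\\ \hline\hline
$0<p<\infty$ & $1+\eps$ & $k$ & $2^{\poly(k/\eps)}\cdot nd\log^2n$ & Theorems~\ref{thm:main} and~\ref{thm:small}\\ \hline
$0<p<\infty$ & $1+\eps$ & $k$ & $2^{\poly(k/\eps)}\cdot (nd)^2\log n$ & deterministic, Theorem~\ref{thm:det}\\ \hline
\end{tabular}
\caption{\small Algorithms for $\ell_p$-LRA with fixed $p$. The error is always compared with that of the best matrix of rank at most $k$.}
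\label{tbl:results}
\end{table}

\subsection{Related work}
For $p=0$, where the error is the number of changed entries, Cohen-Addad et al.~\cite{CFG24} gave a PTAS by solving dense constraint satisfaction problems over the reals. Together with our results, this gives a PTAS for every finite $p\ge0$. For $p=\infty$, Gillis and Shitov~\cite{GS19} proved that the exact problem is NP-hard for $k=1$. Our gap reduction starts from graph coloring, as Peeters~\cite{Pee96} did for matrix completion.

For tensors, Song, Woodruff and Zhong~\cite{SWZ19} and Mahankali, Woodruff and Zhang~\cite{MWZ24} gave fixed-parameter $(1+\eps)$-approximations in the Frobenius norm. The former paper also treats $1\le p<2$, with approximation factors that grow with the rank.

\subsection{Technical ideas}
Our starting point is the near-neighbor structure for curves of Filtser, Filtser and Katz~\cite{FFK23}, which is a bucketing method in the spirit of~\cite{IM98}. They need to represent all $k$-vertex curves within distance $r$ of a long input curve. They first replace the input by a crude $k$-vertex simplification. They then lay a grid whose edge length is proportional to $\eps r$, list only the grid curves within distance $O(r)$ of the simplification, and test each one against the input. Once the alignment with the simplification is fixed, every vertex is confined to its own small ball. Hence the length of the list depends neither on the length of the input nor on its coordinates.

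For us the simplification is a matrix $\Pi$ of rank at most $k$, with error $r=\|A-\Pi\|_p$. An optimal matrix lies within distance $2r$ of $\Pi$. We search this neighborhood at resolution proportional to $\eps r$, move to the best matrix found, and repeat $O(\log(n/\eps)+k)$ times. The search has to overcome two difficulties.

The first is to keep the rank at most $k$. Write $\Pi=U_0M_0V_0^T$ with well-conditioned factors $U_0,V_0$. Every matrix of rank at most $k$ near $\Pi$ has the form
\[
\Pi+[U_0\ X]\,D\,[V_0\ Y]^T ,
\]
where $X$ and $Y$ have $k$ unit columns, and the $2k\times2k$ \emph{core} $D$ has entries of size at most $\poly(k)\cdot r$. The core plays the role of the alignment. A condition on $D$ alone guarantees rank at most $k$ for \emph{all} $X$ and $Y$. The entries of $M_0$ may be arbitrarily large compared with $r$, but we only need grid points near $M_0$, and there are $2^{\poly(k/\eps)}$ of them (Claim~\ref{clm:cores}).

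The second difficulty is that $X$ and $Y$ have $(n+d)k$ entries, and we do not know how their mass is distributed among the rows. We give each row a weight, computed from $A-\Pi$ and the known factors. Rows that are much larger than their weights can be set to zero at little cost. Every row is then confined to a known box, and we round it to its own grid (Claim~\ref{clm:grid}). Moreover, an entry of $A-\Pi$ that is much larger than the product of its two weights is almost unaffected by any such choice. The other entries form a dense labeling problem with bounded costs, which can be solved by enumerating the labels of a small sample (Claim~\ref{clm:label}). No linear sketch is used, so nothing changes at $p=2$.

Several ingredients are standard. Working with the residual of a crude solution follows~\cite{DRVW06,MW21}. Weighting by row and column norms goes back to~\cite{FKV04,FKKV05}, and exhaustive sampling for dense problems to~\cite{AKK99,GGR98}. The lemmas of Section~\ref{sec:prelim} are variants of known facts, which we prove in the form that we need.

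\section{Preliminaries}\label{sec:prelim}
We assume that $2k\le d\le n$. This can be arranged by padding $A$ with zeros, which does not change $\OPT$. We also assume that $0<\eps\le\frac12$, and, until Section~\ref{sec:small}, that $1\le p<\infty$. Running times count arithmetic operations, comparisons, $p$-th powers and roots, and draws of a uniform random number from $[0,1]$. Appendix~\ref{app:bits} discusses finite precision. The hidden constants do not depend on $p$.

\begin{problem}[$(1+\eps)$-approximate $\ell_p$-LRA]\label{prb:lra}
Given $A$, $k$ and $\eps$, find a matrix $B$ of rank at most $k$ with $\|A-B\|_p\le(1+\eps)\OPT$.
\end{problem}

\begin{problem}[$\delta$-improvement]\label{prb:improve}
Given $A$, $k$, a matrix $\Pi$ of rank at most $k$, and $0<\delta\le\frac12$, find a matrix $B$ of rank at most $k$ with $\|A-B\|_p\le\OPT+\delta\|A-\Pi\|_p$.
\end{problem}

\paragraph{Norms and grids.}
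All matrix norms are entrywise. In particular, $\|C\|_\infty$ is the largest absolute value of an entry of $C$. Let $\col(U)$ be the largest $\ell_p$ norm of a column of $U$. Since $\|uv^T\|_p=\|u\|_p\|v\|_p$, the triangle inequality gives, for every $2k\times2k$ matrix $D$,
\begin{equation}\label{eq:upper}
\|UDV^T\|_p\le4k^2\,\|D\|_\infty\col(U)\col(V).
\end{equation}
For $0<\eta\le T$, let $G(T,\eta)$ be the set of integer multiples of $\eta$ in $[-T,T]$. It has at most $3T/\eta$ elements. We always round toward zero. Thus rounding a number of absolute value at most $T$ to $G(T,\eta)$ changes it by at most $\eta$ and does not increase its absolute value.

\paragraph{Elimination.}
Gaussian elimination with complete pivoting gives a crude low-rank approximation; see~\cite{CKM20} for bounds of this type.

\begin{lemma}\label{lem:elim}
Given an $n\times d$ matrix $C$, one can compute in $O(ndk)$ time a matrix $\El(C)$ of rank at most $k$, whose rows lie in the row space of $C$, such that every $B$ of rank at most $k$ satisfies
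\[
\|C-\El(C)\|_\infty\le16^k\|C-B\|_\infty
\qquad\text{and}\qquad
\|\El(C)-B\|_\infty\le17^k\|C-B\|_\infty .
\]
\end{lemma}
\begin{proof}
Set $C_1=C$. If $C_l\neq0$, let $\pi_l$ be an entry of $C_l$ of largest absolute value, say in position $(i_l,j_l)$. Let $f_l$ and $g_l$ be column $j_l$ and row $i_l$ of $C_l/\pi_l$, and set $C_{l+1}=C_l-\pi_lf_lg_l^T$. Row $i_l$ and column $j_l$ are zero in all later matrices, and $|\pi_{l+1}|\le2|\pi_l|$. If $C_l=0$ for some $l\le k+1$, then $C$ has rank at most $k$ and we return $C$. Otherwise we return $\El(C)=\sum_{l\le k}\pi_lf_lg_l^T$, so that $\|C-\El(C)\|_\infty=|\pi_{k+1}|$.

Let $C'$ and $B'$ be the submatrices of $C$ and $B$ on rows $i_1,\dots,i_{k+1}$ and columns $j_1,\dots,j_{k+1}$. Then $C'=W_1\diag(\pi_1,\dots,\pi_{k+1})W_2$, where $W_1$ and $W_2$ are triangular, with ones on the diagonal and all entries of absolute value at most $1$. For such a matrix $W$, solving for the coordinates of $z$ one at a time gives $\|z\|_\infty\le2^k\|Wz\|_\infty$. Also, $|\pi_l|\ge2^{-k}|\pi_{k+1}|$ for all $l\le k+1$. Since $B'$ is singular, there is a vector $z$ with $B'z=0$ and $\|z\|_\infty=1$. Then
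\[
8^{-k}|\pi_{k+1}|\le\|C'z\|_\infty=\|(C'-B')z\|_\infty\le(k+1)\|C-B\|_\infty .
\]
The first bound follows from $k+1\le2^k$, and the second from the triangle inequality.
\end{proof}

\paragraph{Conditioned bases.}
A matrix $U$ is \emph{$\kappa$-conditioned} if its columns have $\ell_p$ norm $1$ and $\|z\|_\infty\le\kappa\|Uz\|_p$ for all $z$. Such bases are a standard tool in $\ell_p$ regression~\cite{DDH09}. We use Auerbach's determinant argument and its local search version~\cite{AK08}.

\begin{lemma}\label{lem:basis}
\begin{enumerate}
\item[(i)] Given a basis of a $k$-dimensional subspace of $\R^n$, one can compute a $4$-conditioned basis $U_0$ of it in $(2k)^{O(k)}n\log n$ time.
\item[(ii)] If $U_0\in\R^{n\times k}$ is $4$-conditioned, then every $2k$-dimensional subspace that contains its columns has an $8k$-conditioned basis of the form $[U_0\ X]$.
\item[(iii)] If $U$ and $V$ are $\kappa$-conditioned, then $\|D\|_\infty\le\kappa^2\|UDV^T\|_p$ for all $D$.
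\end{enumerate}
\end{lemma}
\begin{proof}
(i) Run the elimination above on the given basis. The vectors $f_1,\dots,f_k$ span the subspace, their entries have absolute value at most $1$, and on the pivot rows they form a triangular matrix with ones on the diagonal. Normalize them to obtain a matrix $U$ with unit columns. Its minor on the pivot rows has absolute value at least $n^{-k}$. For any matrix with unit columns, this absolute value is at most $k!$.

Let $Z$ consist of the vectors that have one coordinate equal to $1$ and the others in $G(1,\frac1{4k})$. As long as some $z\in Z$ has $\|Uz\|_p\le\frac12$, choose $a$ with $z_a=1$ and replace column $a$ of $U$ by $Uz/\|Uz\|_p$. This at least doubles the absolute value of the minor, so there are $O(k\log n)$ replacements. Consider the final $U$ and any $z\neq0$. Scale $z$ so that a coordinate of largest absolute value equals $1$, and round the others to obtain $z'\in Z$. Then $\|Uz\|_p\ge\|Uz'\|_p-k\cdot\frac1{4k}\ge\frac14$.

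(ii) Fix coordinates in the subspace, and choose unit columns for $X$ that maximize $|\det[U_0\ X]|$ in these coordinates. The maximum exists and is positive. Let $v=U_0z+Xz'$ be a unit vector. Replacing column $a$ of $X$ by $v$ multiplies the determinant by $z'_a$, so $\|z'\|_\infty\le1$. Hence $\|z\|_\infty\le4\|v-Xz'\|_p\le4(1+k)\le8k$.

(iii) Fix an entry $D_{ab}$. Apply the condition on $U$ to each column of $DV^T$, and then the condition on $V$ to row $a$ of $D$. This gives
\[
\|UDV^T\|_p^p\ge\kappa^{-p}\sum_j|(DV^T)_{aj}|^p\ge\kappa^{-2p}|D_{ab}|^p.\qedhere
\]
\end{proof}

\paragraph{Dense labeling problems.}
Let $t\ge2$ be a constant; for matrices we only need $t=2$. Let $\Sigma$ be a finite set of at least two labels, and let $\mu^l$ be a probability distribution on $[n_l]$ for $l=1,\dots,t$. Each tuple $\mathbf i=(i_1,\dots,i_t)$ has a cost function $c_{\mathbf i}:\Sigma^t\to[0,h]$. A \emph{labeling} $x=(x^1,\dots,x^t)$, where $x^l\in\Sigma^{n_l}$, has cost
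\[
F(x)=\sum_{\mathbf i}\mu^1_{i_1}\cdots\mu^t_{i_t}\;c_{\mathbf i}(x^1_{i_1},\dots,x^t_{i_t}).
\]

\begin{lemma}\label{lem:dense}
For $0<\theta\le h$ there is an algorithm that, with probability at least $\frac12$, finds a labeling of cost at most $\min F+\theta$. It uses $|\Sigma|^{O(s)}n_1\cdots n_t$ operations and cost evaluations, where $s=O\big((h/\theta)^2\log(|\Sigma|h/\theta)\big)$.
\end{lemma}
\begin{proof}
For each $l$, draw an independent sample $S_l$ of $s$ tuples from $\prod_{l'\neq l}\mu^{l'}$. A \emph{guess} assigns a label to each of the $t(t-1)s$ coordinates of the sampled tuples. Given a guess, an index $i\in[n_l]$ and a label $a$, let $\hat f_i(a)$ be the average cost of the tuples of $S_l$ when they are completed by the index $i$ with label $a$. Give $i$ the first label that minimizes $\hat f_i$. In this way each guess defines a labeling. We try all guesses and return the cheapest of these labelings.

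Let $z_0$ be an optimal labeling. Obtain $z_l$ from $z_{l-1}$ by relabeling $[n_l]$ according to the rule above, with the labels of $S_l$ taken from $z_{l-1}$. Then $z_t$ is one of the labelings that we try, and $z_{l-1}$ is independent of $S_l$.

Condition on $z_{l-1}$, and let $f_i(a)$ be the expectation of $\hat f_i(a)$. Any labeling $x$ that agrees with $z_{l-1}$ outside part $l$ has cost $\sum_i\mu^l_if_i(x^l_i)$. With $\rho_i=\max_a|\hat f_i(a)-f_i(a)|$, it follows that
\[
F(z_l)\le F(z_{l-1})+2\sum_i\mu^l_i\rho_i .
\]
Set $\gamma=\theta/(8t)$. By Hoeffding's inequality and a suitable choice of $s$,
\begin{equation}\label{eq:tail}
\Pr[\rho_i>\gamma]\le2|\Sigma|e^{-2s\gamma^2/h^2}\le\gamma/h .
\end{equation}
Since $\rho_i\le h$, we get $\mathbb E\rho_i\le2\gamma$. The nonnegative random variable $F(z_t)-F(z_0)$ therefore has expectation at most $4t\gamma=\theta/2$, and Markov's inequality completes the proof.
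\end{proof}

\section{The $\ell_p$ error for $1\le p<\infty$}\label{sec:main}
Most of this section is devoted to Problem~\ref{prb:improve}. Let $E=A-\Pi$. If $E=0$ we return $\Pi$. Otherwise we scale $A$ and $\Pi$ so that $\|E\|_p=1$, and then $\OPT\le1$. We use the parameters
\[
K=2(8k)^2+1,\qquad L=4k^2K,\qquad \eta=\frac{\delta}{24kL}.
\]

Extend the column space and the row space of $\Pi$ to dimension $k$, if necessary. By Lemma~\ref{lem:basis}(i) we can compute $4$-conditioned matrices $U_0\in\R^{n\times k}$ and $V_0\in\R^{d\times k}$, and a matrix $M_0$, such that $\Pi=U_0M_0V_0^T$. Let $M$ be the $2k\times2k$ matrix with $M_0$ in its upper left corner and zeros elsewhere. For $D\in\R^{2k\times2k}$, $X\in\R^{n\times k}$ and $Y\in\R^{d\times k}$, define
\[
\Delta(D,X,Y)=[U_0\ X]\,D\,[V_0\ Y]^T .
\]
Then
\begin{equation}\label{eq:rank}
\Pi+\Delta(D,X,Y)=[U_0\ X]\,(M+D)\,[V_0\ Y]^T .
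\end{equation}
We call $D$ an \emph{admissible core} if $\rank(M+D)\le k$ and $\|D\|_\infty\le K$. For an admissible core, the matrix~\eqref{eq:rank} has rank at most $k$ for every $X$ and $Y$, and its error is $\|E-\Delta(D,X,Y)\|_p$. By~\eqref{eq:upper}, an admissible core also satisfies
\begin{equation}\label{eq:L}
\|UDV^T\|_p\le L\col(U)\col(V)\qquad\text{for all }U,V.
\end{equation}

\begin{claim}\label{clm:cores}
In $2^{\poly(k/\delta)}$ time one can compute from $M$ a set $\D$ of admissible cores with the following property. For some $D\in\D$ and some $X^*,Y^*$ with unit columns,
\[
\|E-\Delta(D,X^*,Y^*)\|_p\le\OPT+L\eta .
\]
\end{claim}
\begin{proof}
For every $2k\times2k$ matrix $\overline D$ with entries in $G(K,17^{-k}\eta)$, compute $D=\El(M+\overline D)-M$, and put $D$ in $\D$ if $\|D\|_\infty\le K$. These cores are admissible. The number of matrices $\overline D$ is at most $(3K17^k/\eta)^{4k^2}=2^{\poly(k/\delta)}$.

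Let $B^*$ be an optimal solution, so that $\|B^*-\Pi\|_p\le\OPT+1\le2$. The columns of $U_0$ and $B^*$ lie in a common $2k$-dimensional subspace. Let $[U_0\ X^*]$ be the basis of this subspace given by Lemma~\ref{lem:basis}(ii), and define $[V_0\ Y^*]$ in the same way from the rows of $B^*$. Then $B^*-\Pi=\Delta(D^*,X^*,Y^*)$ for some $D^*$, and Lemma~\ref{lem:basis}(iii) gives $\|D^*\|_\infty\le2(8k)^2=K-1$. Both bases have full column rank, so~\eqref{eq:rank} shows that $\rank(M+D^*)=\rank B^*\le k$.

Let $\overline D$ be the rounding of $D^*$, and let $D$ be the matrix computed from it. Apply Lemma~\ref{lem:elim} with $C=M+\overline D$ and $B=M+D^*$. It gives
\[
\|D-D^*\|_\infty\le17^k\|\overline D-D^*\|_\infty\le\eta .
\]
In particular $D\in\D$. By~\eqref{eq:upper}, replacing $D^*$ by $D$ increases the error by at most $4k^2\eta\le L\eta$.
\end{proof}

Next we discretize $X$ and $Y$. Define row and column weights by
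\[
\alpha_i^p=\sum_j|E_{ij}|^p+\sum_a|(U_0)_{ia}|^p+\frac1n,
\qquad
\beta_j^p=\sum_i|E_{ij}|^p+\sum_a|(V_0)_{ja}|^p+\frac1d .
\]
They are positive, and $\sum_i\alpha_i^p=\sum_j\beta_j^p=w$, where $w=k+2\le3k$. Let $\Sigma=G(1/\eta,\eta)^k$. We say that $(X,Y)$ is a \emph{grid pair} if row $i$ of $X$ is $\alpha_ix_i$ and row $j$ of $Y$ is $\beta_jy_j$, where all $x_i$ and $y_j$ belong to $\Sigma$.

\begin{claim}\label{clm:grid}
There are $D\in\D$ and a grid pair $(X,Y)$ with $\|E-\Delta(D,X,Y)\|_p\le\OPT+\delta/2$.
\end{claim}
\begin{proof}
Take $D,X^*,Y^*$ from Claim~\ref{clm:cores}. Let $I$ be the set of indices $i$ such that row $i$ of $X^*$ has an entry of absolute value greater than $\alpha_i/\eta$. Define $J$ in the same way from $Y^*$ and the weights $\beta_j$. Since $\|X^*\|_p^p=k$,
\begin{equation}\label{eq:heavy}
\sum_{i\in I}\alpha_i^p\le k\eta^p\le(k\eta)^p ,
\end{equation}
and the same bound holds for $J$. Obtain $X'$ and $Y'$ from $X^*$ and $Y^*$ by setting the rows in $I$ and in $J$, respectively, to zero. We bound the residual $S=E-\Delta(D,X',Y')$ on three sets that cover all its entries.

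An entry $(i,j)$ with $i\notin I$ and $j\notin J$ has not changed. These entries therefore have norm at most $\OPT+L\eta$.

Now restrict to the rows in $I$. By~\eqref{eq:heavy} and the definition of $\alpha_i$, the restriction of $E$ has norm at most $k\eta$, and so does the restriction of each column of $U_0$. The restriction of $X'$ is zero, and $\col([V_0\ Y'])\le1$. By~\eqref{eq:L}, the rows of $S$ in $I$ have norm at most $k\eta+Lk\eta\le2kL\eta$. Symmetrically, the columns of $S$ in $J$ have norm at most $2kL\eta$. Altogether, $\|S\|_p\le\OPT+5kL\eta$.

Finally, divide row $i$ of $X'$ by $\alpha_i$, round it to $\Sigma$, and multiply it by $\alpha_i$ again. Treat $Y'$ likewise. The result is a grid pair $(X,Y)$ with $\col(X),\col(Y)\le1$, and
\[
\col(X-X'),\ \col(Y-Y')\le\eta w^{1/p}\le3k\eta .
\]
We have
\[
\Delta(D,X,Y)-\Delta(D,X',Y')=[0\ \ X-X']\,D\,[V_0\ Y]^T+[U_0\ X']\,D\,[0\ \ Y-Y']^T ,
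\]
and by~\eqref{eq:L} this matrix has norm at most $6kL\eta$. The error of $(D,X,Y)$ is thus at most $\OPT+11kL\eta\le\OPT+\delta/2$.
\end{proof}

There are too many grid pairs to list. However, the weights turn the choice of a grid pair into a dense labeling problem.

\begin{claim}\label{clm:label}
Let $D$ be an admissible core, and let $\sigma$ be the minimum of $\|E-\Delta(D,X,Y)\|_p$ over all grid pairs. In $2^{(k/\delta)^{O(p)}}nd$ time one can find a grid pair whose error is, with probability at least $\frac12$, at most $(1+3\eta)\sigma+2\eta$.
\end{claim}
\begin{proof}
Let $u_i$ and $v_j$ be row $i$ of $U_0$ and row $j$ of $V_0$. For a grid pair, entry $(i,j)$ of $\Delta(D,X,Y)$ is $\alpha_i\beta_j\varphi_{ij}(x_i,y_j)$, where
\[
\varphi_{ij}(x_i,y_j)=(u_i/\alpha_i,\ x_i)\,D\,(v_j/\beta_j,\ y_j)^T .
\]
The entries of $u_i/\alpha_i$ and $v_j/\beta_j$ have absolute value at most $1$, and those of $x_i$ and $y_j$ at most $1/\eta$. Hence $|\varphi_{ij}|\le L/\eta^2$ for all labels.

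Put $e_{ij}=E_{ij}/(\alpha_i\beta_j)$, $\mu_i=\alpha_i^p/w$ and $\nu_j=\beta_j^p/w$. Then $\mu$ and $\nu$ are probability distributions, and
\[
\|E-\Delta(D,X,Y)\|_p^p=\sum_{i,j}\mu_i\nu_j\cdot w^2\,|e_{ij}-\varphi_{ij}(x_i,y_j)|^p .
\]
Call $(i,j)$ an \emph{outlier} if $|e_{ij}|>L/\eta^3$. Define $c_{ij}=0$ for outliers, and $c_{ij}=w^2|e_{ij}-\varphi_{ij}|^p$ for the other entries. These costs lie in $[0,h]$, where $h=(2w^2L/\eta^3)^p$. Let $F(x,y)$ be the cost of the labeling $(x,y)$ with respect to $c$, $\mu$ and $\nu$, and let $F_0$ be the sum of $|E_{ij}|^p$ over the outliers.

For an outlier, $|e_{ij}-\varphi_{ij}|$ lies between $(1-\eta)|e_{ij}|$ and $(1+\eta)|e_{ij}|$, whatever the labels are. Therefore every grid pair satisfies
\begin{equation}\label{eq:sandwich}
(1-\eta)\big(F(x,y)+F_0\big)^{1/p}\le\|E-\Delta(D,X,Y)\|_p\le(1+\eta)\big(F(x,y)+F_0\big)^{1/p}.
\end{equation}
Apply Lemma~\ref{lem:dense} with $t=2$ and $\theta=\eta^p$. If it succeeds, then by~\eqref{eq:sandwich} the error of the resulting grid pair is at most
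\[
(1+\eta)\big(\min F+F_0+\eta^p\big)^{1/p}\le(1+\eta)\Big(\frac{\sigma}{1-\eta}+\eta\Big)\le(1+3\eta)\sigma+2\eta .
\]
The time bound follows from $h/\theta=(k/\delta)^{O(p)}$ and $\log|\Sigma|=O(k\log(k/\delta))$.
\end{proof}

\paragraph{The improvement step.}
Compute $U_0$, $V_0$, $M$, the weights, and the set $\D$. For each $D\in\D$, find a grid pair $(X,Y)$ by Claim~\ref{clm:label} and form the candidate $\Pi+\Delta(D,X,Y)$. Among these candidates and $\Pi$ itself, return the one closest to $A$, after undoing the scaling.

\paragraph{The algorithm.}
Start with $\Pi=\El(A)$, and let $m=\lceil\log_2(nd\,16^k/\eps)\rceil$. For $8m$ rounds, replace $\Pi$ by the output of the improvement step with $\delta=\eps/4$. Return the last $\Pi$.

\paragraph{Correctness.}
All cores in $\D$ are admissible, so every candidate has rank at most $k$. For the core of Claim~\ref{clm:grid} we have $\sigma\le\OPT+\delta/2\le2$. With probability at least $\frac12$, its candidate has error at most $\OPT+\delta/2+8\eta\le\OPT+\delta$. In this case the step solves Problem~\ref{prb:improve}, and we call the round \emph{successful}.

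We return to the original scale and follow the gap $g=\|A-\Pi\|_p-\OPT$, which never increases. By Lemma~\ref{lem:elim}, at the start
\[
g\le nd\,\|A-\El(A)\|_\infty\le nd\,16^k\,\OPT .
\]
If $g>\eps\OPT$, then a successful round leaves a gap of at most $\frac\eps4(\OPT+g)\le g/2$. Hence $g\le\eps\OPT$ after $m$ successful rounds. Each round is successful with probability at least $\frac12$, given the earlier rounds. So the number of successful rounds stochastically dominates a binomial variable with parameters $8m$ and $\frac12$. By Hoeffding's inequality, it is below $m$ with probability at most $e^{-2m}\le1/n$.

\paragraph{Running time.}
In each round, the bases and weights take $O(ndk)+(2k)^{O(k)}n\log n$ time. There are $2^{\poly(k/\eps)}$ cores, and each takes $2^{(k/\eps)^{O(p)}}nd$ time. Multiplying by the $O(k+\log(n/\eps))$ rounds proves our main result.

\begin{theorem}\label{thm:main}
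For every real $p\ge1$, the $(1+\eps)$-approximate $\ell_p$-LRA problem can be solved in $2^{(k/\eps)^{O(p)}}\cdot nd\log^2n$ time, with success probability at least $1-1/n$.
\end{theorem}

\section{The $\ell_p$ error for $0<p<1$}\label{sec:small}
For $p<1$ the function $\|\cdot\|_p$ violates the triangle inequality. We recover it by changing the absolute value on $\R$. Put $|c|_*=|c|^p$. Then
\[
|cc'|_*=|c|_*|c'|_*,\qquad |c+c'|_*\le|c|_*+|c'|_*,\qquad \|C\|_p^p=\sum_{i,j}|C_{ij}|_* .
\]
Thus $\|\cdot\|_p^p$ is the $\ell_1$ norm for the absolute value $|\cdot|_*$. We run the algorithm of Section~\ref{sec:main} with exponent $1$, and with $|\cdot|_*$ as the absolute value of every vector entry, matrix entry and determinant.

Besides multiplicativity, the triangle inequality and the compactness of unit spheres, the proofs use two facts about the absolute value.
\begin{enumerate}
\item There is a scalar of any prescribed absolute value $a>0$. This is used to normalize $E$ and the basis vectors, and to multiply or divide entries by the weights. The scalar is now $a^{1/p}$.
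\item There are small grids. We now let $G(T,\eta)$ consist of the multiples of $\eta^{1/p}$ in $[-T^{1/p},T^{1/p}]$. Rounding toward zero has the same two properties as before, with respect to $|\cdot|_*$. The grid has at most $3(T/\eta)^{1/p}$ elements.
\end{enumerate}
Lemma~\ref{lem:dense} concerns only the real-valued costs and is unchanged. Hence all error bounds remain valid, and the logarithms of the sizes of $Z$, $\D$ and $\Sigma$ grow by a factor of $O(1/p)$. With accuracy parameter $p\eps/2$, the output satisfies $\|A-B\|_p^p\le(1+p\eps/2)\OPT^p$. Since $(1+p\eps/2)^{1/p}\le e^{\eps/2}\le1+\eps$, we have proved the next statement.

\begin{theorem}\label{thm:small}
For every $0<p<1$, the $(1+\eps)$-approximate $\ell_p$-LRA problem can be solved in $2^{\poly(k/(p\eps))}\cdot nd\log^2n$ time, with success probability at least $1-1/n$.
\end{theorem}

\section{Low-rank approximation of tensors}\label{sec:tensor}
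Fix an order $t\ge3$, on which the hidden constants may now depend, and let $p\ge1$. Let $A\in\R^{n_1\times\dots\times n_t}$ have $N$ entries. By padding, we assume that all $n_l\ge2k$. For a tensor $D$ and matrices $U^1,\dots,U^t$ with columns $u^l_a$, write
\[
D(U^1,\dots,U^t)=\sum_{a_1,\dots,a_t}D_{a_1\dots a_t}\;u^1_{a_1}\otimes\dots\otimes u^t_{a_t}.
\]
The $l$-th \emph{flattening} of a tensor is the matrix whose row $i$ lists the entries with $l$-th index $i$. A tensor has \emph{multilinear rank} at most $k$ if all its flattenings have rank at most $k$. It has \emph{CP rank} at most $k$ if it is a sum of $k$ tensor products of vectors. The second condition implies the first.

Neither rank increases under a map $D\mapsto D(U^1,\dots,U^t)$. If all $U^l$ have full column rank, then both ranks are preserved, as one sees by applying left inverses. Below, ``rank'' stands for either notion, and $\OPT$ is the infimum of $\|A-B\|_p$ over tensors $B$ of rank at most $k$. For CP rank this infimum may be zero without being attained~\cite{dSL08}, so an additive term is needed in the guarantee.

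\paragraph{Cores.}
Let $\Pi$ have rank at most $k$, and normalize $E=A-\Pi$ to have norm $1$. Fix any $B^*$ of rank at most $k$ with $\|A-B^*\|_p\le\min\{1,\OPT+\delta\}$. Set
\[
K=2(8k)^t+1,\qquad L=(2k)^tK,\qquad\eta=\frac{\delta}{12tkL}.
\]
For each $l$, compute a $4$-conditioned matrix $U^l_0$ with $k$ columns, whose span contains the columns of the $l$-th flattening of $\Pi$. Then $\Pi=M_0(U_0^1,\dots,U_0^t)$ for some $M_0$. Pad $M_0$ with zeros to a tensor $M$ of side $2k$, and define admissible cores as before. The candidates are
\[
\Pi+D\big([U^1_0\ X^1],\dots,[U^t_0\ X^t]\big)=(M+D)\big([U^1_0\ X^1],\dots,[U^t_0\ X^t]\big),
\]
and they have rank at most $k$ whenever $D$ is admissible.

Inequality~\eqref{eq:L} becomes $\|D(U^1,\dots,U^t)\|_p\le L\prod_l\col(U^l)$. To extend Lemma~\ref{lem:basis}(iii), let $D_a$ be the slice of $D$ with first index $a$. If $U^1$ is $\kappa$-conditioned, then applying this condition to each column of the first flattening gives
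\[
\|D_a(U^2,\dots,U^t)\|_p\le\kappa\|D(U^1,\dots,U^t)\|_p .
\]
By induction, $\|D\|_\infty\le\kappa^t\|D(U^1,\dots,U^t)\|_p$ when all $U^l$ are $\kappa$-conditioned. As in Claim~\ref{clm:cores}, it follows that $B^*$ is a candidate whose factors have unit columns and whose core $D^*$ is admissible, with $\|D^*\|_\infty\le K-1$. We need a list that contains an admissible core $D$ with $\|D-D^*\|_\infty\le\eta$.

For multilinear rank, extend $\El$ to tensors by applying Lemma~\ref{lem:elim} to the $t$ flattenings in succession. Each application replaces the rows of one flattening by linear combinations of them, so it does not increase the ranks of the others. Thus $\El(C)$ has multilinear rank at most $k$, and
\begin{equation}\label{eq:tensorel}
\|\El(C)-B\|_\infty\le17^{kt}\|C-B\|_\infty
\end{equation}
for every $B$ of multilinear rank at most $k$. The construction in Claim~\ref{clm:cores} now works with the grid $G(K,17^{-kt}\eta)$.

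For CP rank, take each $\overline D$ with entries in $G(K,\eta/2)$, and look for a tensor $C$ of CP rank at most $k$ with $\|C-M-\overline D\|_\infty\le\eta/2$. If one is found, put $D=C-M$ in the list, provided that $\|D\|_\infty\le K$. When $\overline D$ is the rounding of $D^*$, such a $C$ exists, and any choice of it gives $\|D-D^*\|_\infty\le\eta$. The search is a system of $2(2k)^t$ inequalities of degree $t$ in $2tk^2$ unknowns. By Basu, Pollack and Roy~\cite{BPR96}, a system of $q$ polynomial inequalities of degree $t$ in $v$ unknowns can be decided with $(qt)^{O(v)}$ arithmetic operations. Within the same bound, one obtains a solution expressed through a real root of a univariate polynomial. For CP rank only, we add the extraction of such a root to the allowed operations. The list then takes $2^{\poly(k/\delta)}$ time.

\paragraph{Grids and labels.}
Define the weights $\alpha^l_i$ as in Section~\ref{sec:main}, from the rows of $U^l_0$ and of the $l$-th flattening of $E$. In the proof of Claim~\ref{clm:grid} there is now a set $I_l$ for each $l$. The entries of the residual whose $l$-th index lies in $I_l$ have norm at most $2kL\eta$, and rounding the $l$-th factor costs at most $3kL\eta$. So some core in the list and some grid factors have error at most
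\[
\|A-B^*\|_p+L\eta+5tkL\eta\le\|A-B^*\|_p+\delta/2 .
\]
In Claim~\ref{clm:label}, we divide each entry by the product of its $t$ weights. Then $|\varphi_{\mathbf i}|\le L/\eta^t$, the outliers are the entries with $|e_{\mathbf i}|>L/\eta^{t+1}$, and the factor $w^2$ becomes $w^t$. The costs are at most $h=(2w^tL/\eta^{t+1})^p$, inequality~\eqref{eq:sandwich} is unchanged, and Lemma~\ref{lem:dense} applies with $t$ parts. With probability at least $\frac12$, the improvement step therefore returns a tensor of error at most $\|A-B^*\|_p+\delta\le\OPT+2\delta$.

\paragraph{The algorithm.}
Iterate the step with $\delta=\eps/8$. As before, a successful round halves any gap greater than $\eps\OPT$. For multilinear rank we start from $\El(A)$, whose error is at most $2N17^{kt}\OPT$ by~\eqref{eq:tensorel}, and run $8\lceil\log_2(2N17^{kt}/\eps)\rceil$ rounds. For CP rank we start from zero and run $8m$ rounds, for a given integer $m\ge1$.

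\begin{theorem}\label{thm:tensor}
Let $p\ge1$, and let $A$ be a tensor of fixed order with $N$ entries.
\begin{enumerate}
\item[(i)] A tensor of multilinear rank at most $k$ and error at most $(1+\eps)\OPT$ can be found in $2^{(k/\eps)^{O(p)}}N\log^2N$ time, with probability at least $1-1/N$.
\item[(ii)] If root extraction is allowed, a tensor of CP rank at most $k$ and error at most $(1+\eps)\OPT+2^{-m}\|A\|_p$ can be found in $2^{(k/\eps)^{O(p)}}mN\log N$ time, with probability at least $1-e^{-2m}$.
\end{enumerate}
In each case, $\OPT$ refers to the corresponding notion of rank.
\end{theorem}

\section{The $\ell_\infty$ error}\label{sec:hard}
We reduce from $3$-coloring. Given a graph with $n$ vertices, we construct a square matrix $A$ whose rows and columns are indexed by the three colors and the $n$ vertices. Let $\one=(1,1,1)^T$, and let $Q$ be the $3\times3$ matrix with $6$ on the diagonal and $-3$ elsewhere. It has rank $2$, it annihilates $\one$, and it multiplies the vectors orthogonal to $\one$ by $9$.

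The color--color block of $A$ is $Q+\frac12\one\one^T$. All color--vertex and vertex--color entries are $\frac16$. For vertices $u$ and $v$,
\[
A_{uv}=\begin{cases}\frac12+\frac2{27}&\text{if }u=v,\\[2pt]-\frac12&\text{if $uv$ is an edge},\\[2pt]0&\text{otherwise.}\end{cases}
\]

\begin{claim}\label{clm:complete}
If the graph is $3$-colorable, then some $B$ of rank at most $2$ has $\|A-B\|_\infty\le\frac12$.
\end{claim}
\begin{proof}
Let $f_c$ be the $c$-th coordinate vector minus $\frac13\one$. These three vectors span a plane, and $f_c\cdot f_{c'}$ is $\frac23$ if $c=c'$ and $-\frac13$ otherwise. Assign to color $c$ the row vector $9f_c$ and the column vector $f_c$. Assign to a vertex of color $c$ the row vector $f_c$ and the column vector $f_c/9$. Let $B$ be the matrix of inner products. Its color--color block is $Q$, and its mixed entries are $\frac23$ or $-\frac13$. The entry $B_{uv}$ is $\frac2{27}$ if $u$ and $v$ have the same color, and $-\frac1{27}$ otherwise. For a proper coloring, every entry is within $\frac12$ of the corresponding entry of $A$.
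\end{proof}

\begin{claim}\label{clm:sound}
There is an absolute constant $\gamma\in(0,1]$ such that, if some $B$ of rank at most $2$ has $\|A-B\|_\infty\le\frac{1+\gamma}2$, then the graph is $3$-colorable.
\end{claim}
\begin{proof}
For an edge $uv$, let $A'$ be the $5\times5$ principal submatrix of $A$ on the colors, $u$ and $v$. It is the same matrix for every edge of every graph. For a $5\times5$ matrix $B'$, let $x_u,x_v\in\R^3$ be its rows $u,v$ restricted to the color columns, and let $y_u,y_v\in\R^3$ be its columns $u,v$ restricted to the color rows. Call $B'$ \emph{bad} if it has rank at most $2$ and the vectors $x_u$ and $x_v$ attain their largest entries at a common color.

We show that no bad $B'$ has $\|A'-B'\|_\infty\le\frac12$. Suppose that one does. Its color--color block is $Q+W$, where the entries of $W$ lie in $[0,1]$. This block is singular, so $(Q+W)z=0$ for some $z$ with $\|z\|_\infty=1$. If $\bar z$ is the average entry of $z$, then
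\[
9\|z-\bar z\one\|_\infty=\|Qz\|_\infty=\|Wz\|_\infty\le3 .
\]
Hence $|\bar z|\ge\frac23$, and all entries of $z$ are nonzero and have the same sign. Since $\one^TWz=-\one^TQz=0$, we conclude that $W=0$.

The color--color block is thus $Q$, which has rank $2$. So the color rows span the row space of $B'$, and the color columns span its column space. For $i,j\in\{u,v\}$, it follows that $x_i$ and $y_j$ are orthogonal to $\one$. If $\lambda$ expresses row $i$ in terms of the color rows, then $x_i=Q\lambda$ and
\[
B'_{ij}=\lambda\cdot y_j=\tfrac19\,\lambda\cdot Qy_j=\tfrac19\,x_i\cdot y_j .
\]
The entries of $x_i$ and $y_j$ are at least $-\frac13$. Therefore $a_i=x_i+\frac13\one$ and $b_j=y_j+\frac13\one$ are probability vectors, and $B'_{ij}=\frac19(a_i\cdot b_j-\frac13)$. From $B'_{ii}\ge\frac2{27}$ we get $a_i\cdot b_i\ge1$, so $a_i$ and $b_i$ are the same coordinate vector. As $B'$ is bad, this vector is the same for $u$ and $v$. Then $B'_{uv}=\frac2{27}>A'_{uv}+\frac12$, a contradiction.

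The bad matrices form a closed set, so their distance from $A'$ is attained, and it is greater than $\frac12$. Choose $\gamma\in(0,1]$ such that this distance exceeds $\frac{1+\gamma}2$. Given $B$ as in the claim, color each vertex $u$ with a color $c$ that maximizes $B_{uc}$. A monochromatic edge would give a bad submatrix within distance $\frac{1+\gamma}2$ of $A'$, so the coloring is proper.
\end{proof}

Let $\eps_0=\gamma/3$. Take either $p=\infty$, or an integer $p=O(\log n)$ with $(n+3)^{2/p}\le1+\eps_0$. If the graph is $3$-colorable, then by Claim~\ref{clm:complete} every $(1+\eps_0)$-approximate solution $B$ for $k=2$ satisfies
\[
\|A-B\|_\infty\le\|A-B\|_p\le\frac{(1+\eps_0)^2}{2}\le\frac{1+\gamma}2 .
\]
Otherwise, by Claim~\ref{clm:sound}, no matrix of rank at most $2$ has $\|A-B\|_\infty\le\frac{1+\gamma}2$. The $3$-coloring problem is NP-hard, and under ETH it has no algorithm with running time $2^{o(n)}$~\cite{IPZ01}. Since $2^{2^{o(p)}}=2^{n^{o(1)}}$ for our finite $p$, both parts of the next theorem follow.

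\begin{theorem}\label{thm:hard}
There is a constant $\eps_0>0$ such that, for $k=2$, the $(1+\eps_0)$-approximate $\ell_\infty$-LRA problem is NP-hard. Under ETH, no deterministic Turing machine solves $(1+\eps_0)$-approximate $\ell_p$-LRA for $k=2$ and all integers $p\ge1$ in $2^{2^{o(p)}}\poly(n)$ time, even when the entries come from a fixed finite set.
\end{theorem}

\appendix

\section{A deterministic algorithm using expander walks}\label{app:det}
For matrices, the only random choices are the two samples in Lemma~\ref{lem:dense}. Each is drawn from a distribution $\mu$ on a set $[n']$, where $n'\in\{n,d\}$. The analysis uses only their mutual independence and the bound $\Pr[\rho_i>\gamma]\le\gamma/h$ in~\eqref{eq:tail}. We obtain this bound from a small sample space.

For every perfect square $q>1$ there is an explicit $8$-regular graph on $q$ vertices whose nontrivial normalized eigenvalues have absolute value at most $\lambda=5\sqrt2/8$~\cite[Section~8]{HLW06}. Consider a random walk with $s$ vertices and a uniform start, and any function from the vertices to $[0,1]$. The average of the function along the walk differs from its mean by more than $\xi$ with probability at most $2e^{-(1-\lambda)\xi^2s/4}$~\cite{Hea08}.

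Let $q$ be the smallest perfect square that is at least $2n'h/\gamma$. Map the vertices to $[n']$ so that the number of preimages of each $i$ differs from $q\mu_i$ by at most $1$. Replacing $\mu$ by the image of the uniform distribution changes the mean of any function with values in $[0,h]$ by at most $hn'/q\le\gamma/2$. Use the image of a random walk as the sample. Then
\[
\Pr[\rho_i>\gamma]\le2|\Sigma|e^{-(1-\lambda)s\gamma^2/(16h^2)},
\]
which is at most $\gamma/h$ after $s$ is increased by a constant factor.

It follows that some pair of walks yields a labeling of cost at most $\min F+\theta$. There are $O(nd\,(h/\theta)^2\,64^s)$ pairs. We try all of them and keep the cheapest labeling. Every round of the algorithm is now successful, and the number of cost evaluations grows by the number of pairs.

\begin{theorem}\label{thm:det}
The $(1+\eps)$-approximate $\ell_p$-LRA problem can be solved deterministically in time $2^{(k/\eps)^{O(p)}}(nd)^2\log n$ for $p\ge1$, and in time $2^{\poly(k/(p\eps))}(nd)^2\log n$ for $0<p<1$.
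\end{theorem}

\section{Remark on finite precision}\label{app:bits}
Our upper bounds are stated and proved in the arithmetic model of Section~\ref{sec:prelim}. This remark indicates why the matrix algorithm does not depend on long numbers. Suppose that $p\ge1$ is rational and that $A$ has $b$-bit integer entries.

Powers and roots serve only to compute normalizing factors, weights and costs, for which rational approximations of small relative error suffice. The bound on the rank uses only the identity $\Pi=U_0M_0V_0^T$ and the condition $\rank(M+D)\le k$. Both are maintained by exact rational linear algebra.

The numbers can also be shortened after each round. Elimination writes the current solution as $\Pi=\sum_{l\le k}\pi_lf_lg_l^T$, where $\|f_l\|_\infty,\|g_l\|_\infty\le1$ and $|\pi_l|\le2^k\|\Pi\|_\infty$. Rounding these factors keeps the rank at most $k$. If $\rank A>k$, then the $(k+1)$-st pivot of $A$ is a nonzero integer divided by a $k\times k$ minor of $A$. Lemma~\ref{lem:elim} then gives $\OPT\ge1/(16^k\,k!\,2^{bk})$. So rounding the factors to $\poly(k,b,\log(n/\eps))$ bits changes the error by a negligible fraction of $\eps\OPT$.

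\end{document}
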